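\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{extA}{Lines from negative curves}
\newtheorem*{extB}{Free curves in the smooth locus}
\newtheorem*{extC}{Generic semipositivity}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\tX}{\widetilde X}
\newcommand{\tD}{\widetilde D}
\newcommand{\tU}{\widetilde U}
\newcommand{\tP}{\widetilde P}
\newcommand{\kbar}{\overline\kappa}
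\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Spec}{Spec}

\title[Affine lines on log Calabi--Yau pairs]{Non-toric rationally connected log Calabi--Yau pairs contain affine lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a rationally connected projective manifold and $D$ a simple normal crossings anticanonical divisor. We show that either $(X,D)$ is toric, or $X\setminus D$ contains a divisor covered by affine lines. For an arbitrary log smooth Calabi--Yau pair, $X\setminus D$ contains no affine line exactly when a finite \'etale cover of it is a principal torus bundle over a compact Calabi--Yau manifold without rational curves.

We also describe affine manifolds in which no divisor is covered by affine lines. A finite \'etale cover of such a manifold carries an action of a torus whose dimension is complementary to the logarithmic Kodaira dimension. If the latter is zero, the cover is itself a torus.
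\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

The ground field is $\C$, and varieties are irreducible. An \emph{affine line} in a variety $V$ is a nonconstant morphism $\A^1\to V$. A \emph{family of affine lines} is a morphism $\A^1\times B\to V$, with $B$ a variety, which is nonconstant on $\A^1\times\{b\}$ for general $b$. We call $V$ \emph{$\A^1$-uniruled} if some such family is dominant. An \emph{$\A^1$-uniruled divisor} is a prime divisor with this property.

A \emph{log smooth Calabi--Yau pair} consists of a projective manifold $X$ and a reduced simple normal crossings (SNC) divisor $D$ with
\[
K_X+D\sim_\Q 0 .
\]
It is \emph{toric} if $X$ is a toric variety and $D$ is the complement of the open orbit.

\subsection{Results}

A long-standing conjecture predicts that a projective manifold with $K\sim_\Q0$ contains a rational curve unless it is an \'etale quotient of an abelian variety; see \cite{HBW,Ogu} for work on threefolds. On open varieties, affine lines take the place of rational curves. The logarithmic form of the problem asks which Calabi--Yau pairs $(X,D)$ have an affine line in $X\setminus D$. Our first theorem answers this when $X$ is rationally connected, and shows that any further difficulty comes from the compact case.

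\begin{theorem}\label{thm:CY}
Let $(X,D)$ be a log smooth Calabi--Yau pair of dimension $n\ge2$, and put $U=X\setminus D$.
\begin{enumerate}
\item If $X$ is rationally connected, then either $(X,D)$ is toric, or $U$ contains an $\A^1$-uniruled divisor.
\item In general, $U$ contains no affine line if and only if a finite \'etale cover of $U$ is a principal $\Gm^k$-bundle, for some $k\ge0$, over a projective manifold $S$ with $K_S\sim_\Q0$ that contains no rational curve.
\end{enumerate}
\end{theorem}

Guenancia has introduced irreducible Calabi--Yau pairs and irreducible holomorphic symplectic pairs with $D\neq0$. In the log smooth case they are rationally connected \cite[Theorem~A]{Gue}. They have no logarithmic one-forms, so they are not toric. By (1), all of them contain affine lines. Thus the conjecture on rational curves holds, in every dimension, for the logarithmic counterparts of the irreducible Calabi--Yau and hyperk\"ahler manifolds.

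Projective K3 surfaces contain rational curves \cite{MM}. Hence (2) also gives a complete answer for threefolds with $D\ne0$: there is no affine line exactly when a finite \'etale cover of $U$ is a principal torus bundle over an abelian variety. We prove nothing new when $D=0$.

Our second theorem concerns affine varieties of any logarithmic Kodaira dimension $\kbar$.

\begin{theorem}\label{thm:affine}
Let $U$ be a smooth affine variety of dimension $n\ge2$ that contains no $\A^1$-uniruled divisor. Then $\kbar(U)\ge0$, and a finite \'etale Galois cover $\tU$ of $U$ carries a faithful action of a torus $T$ with closed general orbits, where
\[
\dim T=n-\kbar(U).
\]
If $\kbar(U)=0$, then $\tU\simeq\Gm^n$. If $U$ contains no affine line at all, then all stabilizers of $T$ are finite.
\end{theorem}

In particular, the \'etale quotients of tori are the only affine manifolds with $\kbar=0$ and no affine line. Since a torus action without fixed points forces the Euler characteristic to vanish, an affine manifold with nonzero Euler characteristic either is of log general type or contains an affine line. This applies to every contractible affine manifold.

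For surfaces these questions can be approached through classification. X.~Chen and Zhu \cite{CZ1} asked which log K3 surfaces contain infinitely many affine lines, and answered this for genuine log K3 surfaces of type~II. They studied general affine complete intersections in \cite{CZ2}.

In higher dimension, the general existence theorems known to us all require a curve of negative $(K_X+D)$-degree. Lu--Zhang \cite{LZ} and Svaldi \cite{Sva} find an affine line in some stratum when $K_X+D$ is not nef. J.-C.~Chen and Tseng \cite{CT1} recently proved the log bend-and-break conjecture of Keel and McKernan \cite{KMc}, using the jet method of Guo and Xie \cite{GX}. A Calabi--Yau pair has no negative curve, and its affine lines never cover it. We will use \cite{CT1}, and the results on singular Fano varieties in \cite{CT2,Xu}, on auxiliary models.

Part~\ref{part:torus} constructs a torus action on any good minimal model that has no $\A^1$-uniruled divisor. Part~\ref{part:appl} deduces the two theorems.

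\part{Construction of a torus action}\label{part:torus}

\section{Overview: the torus action}\label{sec:overview}

A \emph{cover} is a finite surjective morphism of normal varieties. It is \emph{quasi-\'etale} if it is \'etale in codimension one. For singularities of pairs and the minimal model program (MMP) we follow \cite{KM}. This part is devoted to the following statement.

\begin{theorem}\label{thm:torus}
Let $(X,D)$ be a projective $\Q$-factorial dlt pair of dimension $n\geq2$, with $D$ reduced and $K_X+D$ semiample. Let $X\to Z$ be the fibration defined by $K_X+D$. Suppose that $U=X\setminus D$ contains no $\A^1$-uniruled divisor. Then there are a quasi-\'etale Galois cover $\pi:\tX\to X$ and a torus $T\subset\Aut(\tX)$ preserving $\tD=\pi^{-1}(D)$ with the following properties.
\begin{enumerate}
\item The morphism $\tX\to Z$ is $T$-invariant.
\item Let $\tP$ be a component of $\tD$ that dominates $Z$. Then $\ord_{\tP}g=0$ for every nonzero $g\in\C(\tX)^T$, and a nontrivial one-parameter subgroup of $T$ fixes $\tP$ pointwise.
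\end{enumerate}
\end{theorem}

\subsection{Proof strategy}

Fix a component $P$ of $D$ that dominates $Z$. The MMP for $K_X+D-P$ over $Z$ ends with a Mori fiber space. A contracted divisor outside $D$ would be $\A^1$-uniruled, so the program changes $U$ only in codimension two (Section~\ref{sec:mmp}). Up to this change, $U$ is affine over the base of the Mori fiber space.

Take a free rational curve in a fiber, and deform it while keeping fixed the points of its domain that map to $D$. This gives a family $H$ of maps from one punctured line $\Gamma$ to $U$, with $\dim H\ge n$. By a rescaling argument (Section~\ref{sec:poles}), a pole of a Taylor coefficient of these maps produces an affine line. It follows that the evaluations
\[
e_z:H\to U,\qquad z\in\Gamma\text{ general},
\]
are dominant and generically finite, and that the multivalued vector field $\partial e_z/\partial z$ has no pole over a divisor of $U$. A separate argument with pluricanonical forms shows that this field is logarithmic along $D$ (Section~\ref{sec:family}).

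Such a field becomes single-valued on a quasi-\'etale cover (Section~\ref{sec:descent}). Our curves therefore lie in orbits of an automorphism group, and, being rational, in orbits of its torus $T$. They meet $P$, and this gives (2).

\subsection{Results used}

Besides the MMP of \cite{BCHM} and standard facts on group actions, we rely on three theorems.

\begin{extA}[Chen--Tseng, {\cite[Theorem~1.1]{CT1}}]
Let $B$ be a reduced SNC divisor on a projective manifold $W$, and let $C\not\subset B$ be an integral curve with $(K_W+B)\cdot C<0$. Then all but finitely many points of $C$ lie on an affine line in $W\setminus B$.
\end{extA}

\begin{extB}[Xu, {\cite[Theorem~1.1]{Xu}}; Chen--Tseng, {\cite[Corollary~6.2]{CT2}}]
The smooth locus of a positive-dimensional klt Fano variety contains a complete free rational curve.
\end{extB}

\begin{extC}[Campana--P\u aun, {\cite[Theorem~1.3]{CP}}]
Let $B$ be a reduced SNC divisor on a projective manifold $W$, with $K_W+B$ pseudoeffective. Then every torsion-free quotient of $\Omega^1_W(\log B)$ has nonnegative degree on every movable curve class.
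\end{extC}

\section{Affine lines from poles}\label{sec:poles}

\subsection{Families of affine lines}

Let $\overline V$ be a projective closure of a quasi-projective variety $V$. The maps $\PP^1\to\overline V$ of a given degree that send $\A^1$ into $V$ form a constructible set. So the affine lines in $V$ belong to countably many families.

\begin{lemma}\label{lem:few}
Let $U$ be a quasi-projective variety of dimension $n\ge2$. Then $U$ contains no $\A^1$-uniruled divisor if and only if
\begin{equation}\label{eq:few}
\text{every family of affine lines in $U$ has image of dimension at most $n-2$.}\tag{$*$}
\end{equation}
In this case, a very general point of $U$ lies on no affine line.
\end{lemma}

\begin{proof}
The $\A^1$-uniruled divisors are the closures of the images of dimension $n-1$. Suppose that a family $\A^1\times B\to U$ is dominant. At a general point $(t,b)$ its differential has rank $n$ and is nonzero along $\A^1$. Restrict the family to an $(n-2)$-dimensional subvariety of $B$ which is smooth at $b$ with general tangent space. The new image has dimension $n-1$. This proves the equivalence. The last assertion follows from countability.
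\end{proof}

Note that \eqref{eq:few} passes to dense open subsets.

\begin{lemma}\label{lem:negative}
Let $B$ be a reduced SNC divisor on a projective manifold $W$. If a general point of $W$ lies on an integral curve of negative $(K_W+B)$-degree, then $W\setminus B$ is $\A^1$-uniruled.
\end{lemma}

\begin{proof}
Otherwise $B$ and all affine lines of $W\setminus B$ lie in a countable union of proper closed subsets. A negative curve through a point outside this union meets it in a countable set. This contradicts \cite[Theorem~1.1]{CT1}.
\end{proof}

\subsection{Rescaling}

The next lemma is an algebraic form of Brody--Zalcman rescaling. It is close in spirit to Jelonek's work on the non-properness set of a polynomial map \cite{Jel}.

Let $V\subset\A^N$ be a closed subvariety, $\Gamma\subset\A^1$ a nonempty open subset, $B$ a variety, and $F=(F_1,\dots,F_N):\Gamma\times B\to V$ a morphism. For $z_0\in\Gamma$, expand
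\[
F_j=\sum_{i\ge0}c_{j,i}\,(z-z_0)^i,\qquad c_{j,i}\in\OO(B).
\]

\begin{lemma}\label{lem:rescale}
Let $w$ be a divisorial valuation of $\C(B)$ with residue field $k$. Suppose that $w(c_{j,0})\ge0$ for all $j$, and that $w(c_{j,i})<0$ for some $j$ and $i$. Then there is a nonconstant $k$-morphism $\A^1_k\to V_k$ that sends $0$ to the reduction of $(c_{1,0},\dots,c_{N,0})$.
\end{lemma}

\begin{proof}
Since $F_j\in\OO(\Gamma)\otimes_\C\OO(B)$, the $c_{j,i}$ span a finite-dimensional $\C$-vector space. Their valuations are therefore bounded below, and the maximum
\[
a=\max_{j,\ i\ge1}\frac{-w(c_{j,i})}{i}
\]
exists and is a positive rational number. Adjoin a root of a uniformizer $t$ so that $t^a$ is defined. This does not change the residue field. The power series
\[
G_j(u)=\sum_{i\ge0}c_{j,i}\,t^{ai}u^i
\]
satisfy the equations of $V$, and their coefficients are integral. These coefficients have positive valuation for large $i$, and at least one with $i\ge1$ is a unit. So the reductions of the $G_j$ are polynomials, not all constant. They satisfy the equations of $V$, because those have coefficients in $\C$.
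\end{proof}

\begin{corollary}\label{cor:rigid}
Suppose that $B$ is a curve, that $F(z_0,b)=x$ for all $b\in B$, and that the maps $F(\cdot,b)$ are not all equal. Then $x$ lies on an affine line in $V$.
\end{corollary}

\begin{proof}
Some $c_{j,i}$ is nonconstant, so it has a pole on the smooth projective model of $B$. Apply Lemma~\ref{lem:rescale} at that pole, where $k=\C$.
\end{proof}

\section{Affine lines and the minimal model program}\label{sec:mmp}

In this section $X$ is a projective $\Q$-factorial variety of dimension $n\geq 2$, $D$ is a reduced divisor, and $U=X\setminus D$.

\subsection{Contracted divisors}

\begin{lemma}\label{lem:contracted}
Let $\phi$ be a divisorial contraction of an extremal ray $R$ on $X$ with $(K_X+D)\cdot R\le0$. If its exceptional divisor $E$ is not contained in $D$, then $E\cap U$ is $\A^1$-uniruled.
\end{lemma}

\begin{proof}
Let $p:W\to X$ be a log resolution of $(X,D+E)$, and write
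\[
K_W+E_W+\Theta=p^*(K_X+D+E),
\]
where $E_W$ is the strict transform of $E$. Let $E^\nu$ be the normalization of $E$. The pushforward of $\Theta|_{E_W}$ to $E^\nu$ is the different $\Diff$. It is effective, and $K_{E^\nu}+\Diff$ is the pullback of $K_X+D+E$; see \cite[Section~4.1]{Kol13}.

\smallskip\noindent\emph{The different over $D$.}
We claim that a prime divisor $Q\subset E^\nu$ mapping into $D$ has coefficient at least $1$ in $\Diff$. Let $x\in E_W$ be a general point of the strict transform of $Q$. Let $N$ be the union of $E_W$ and the components of $\Theta$ with coefficient at least $1$. At most one component of $\Theta$ passes through $x$. So if the claim fails, $N$ coincides with $E_W$ near $x$. The map $E_W\to X$ is quasi-finite at $x$, and hence $x$ is an isolated point of $N\cap p^{-1}(p(x))$. This set also contains a point of the strict transform of $D$, which is different from $x$. That contradicts the connectedness theorem \cite[Theorem~5.48]{KM}.

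\smallskip\noindent\emph{Negative curves.}
Let $B$ be the reduced inverse image of $D$ in $E_W$. It is an SNC divisor. Let $\gamma$ be a general complete-intersection curve in a component of a general fiber of $E^\nu\to\phi(E)$. Such curves cover a dense open subset of $E^\nu$. They avoid the codimension-two set over which $E_W\to E^\nu$ is not an isomorphism. By the claim,
\[
(K_{E_W}+B)\cdot\gamma\le(K_{E^\nu}+\Diff)\cdot\gamma=(K_X+D+E)\cdot\gamma .
\]
The right side is negative, since $E\cdot R<0$. By Lemma~\ref{lem:negative}, $E_W\setminus B$ is $\A^1$-uniruled, and it maps birationally onto $E\cap U$.
\end{proof}

\subsection{The complement of the boundary}

\begin{proposition}\label{prop:mmp}
Let $X=X_0\dashrightarrow\cdots\dashrightarrow X_\ell=X'$ be a sequence of divisorial contractions and flips in an MMP for a klt pair on $X$, with extremal rays $R_i$. Let $A$ be an effective $\Q$-divisor supported in $D$. Suppose that the pushforwards $D_i$, $A_i$ of $D$, $A$ to $X_i$ satisfy
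\[
(K_{X_i}+D_i)\cdot R_i\le0,\qquad A_i\cdot R_i>0
\]
for every $i<\ell$. If $U$ satisfies \eqref{eq:few}, then $X'\dashrightarrow X$ identifies $U'=X'\setminus D_\ell$ with an open subset of $U$ whose complement has codimension at least two.
\end{proposition}

\begin{proof}
Since \eqref{eq:few} passes to open subsets, we may assume that $\ell=1$.

For a flip, $A_1$ is negative on the flipped curves. The flipped locus is therefore contained in $\Supp A_1\subset D_1$. So $U'$ is the complement in $U$ of the flipping locus.

For a divisorial contraction $\phi$ with exceptional divisor $E$, write $\phi^*A_1=A+cE$. Intersecting with $R_0$ gives $c>0$, so $\phi(E)\subset\Supp A_1\subset D_1$. Hence $U'=U\setminus E$. By Lemma~\ref{lem:contracted} and \eqref{eq:few}, we have $E\subset D$, and so $U'=U$.
\end{proof}

\section{Descending multivalued vector fields}\label{sec:descent}

For the rest of Part~\ref{part:torus}, $(X,D)$ is as in Theorem~\ref{thm:torus}. Let $X^\circ\subset X$ be the complement of the singular loci of $X$ and $D$.

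For a cover $\rho:Y\to X$, put
\[
\mathfrak v(Y)=H^0\bigl(\rho^{-1}(X^\circ),\,\rho^*T_{X^\circ}(-\log D)\bigr).
\]
A rational section of $\rho^*T_{X^\circ}(-\log D)$ lies in $\mathfrak v(Y)$ as soon as it is regular at the generic point of every prime divisor of $Y$. If $\rho$ is quasi-\'etale, then $\mathfrak v(Y)$ is the space of derivations of $\OO_Y$ that preserve the ideal of $\rho^{-1}(D)$. It is then the Lie algebra of the group of automorphisms of $(Y,\rho^{-1}(D))$.

The following lemma is a logarithmic variant of the main step in Hwang--Kebekus--Peternell \cite{HKP}. A similar use of inertia groups appears in \cite[Lemma~2.7]{Gue}.

\begin{lemma}\label{lem:descent}
Let $\rho:Y\to X$ be a Galois cover. Then $\dim\mathfrak v(Y)\le n$, and $\rho$ factors through a quasi-\'etale Galois cover $Y_1\to X$ with $\mathfrak v(Y_1)=\mathfrak v(Y)$.
\end{lemma}

\begin{proof}
We may assume that $\mathfrak v(Y)\neq0$. The $\C(Y)$-span of $\mathfrak v(Y)$ is stable under the Galois group. It is therefore the generic fiber of $\rho^*\cE$ for a saturated subsheaf $\cE\subset T_{X^\circ}(-\log D)$, say of rank $r$. After removing a subset of codimension two from $X^\circ$, we may assume that $\cE$ is a subbundle. Put $Y^\circ=\rho^{-1}(X^\circ)$.

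Let $\mu:W\to X$ be a log resolution, and let $B$ be the sum of the strict transform of $D$ and all exceptional divisors. The divisor $K_W+B$ is pseudoeffective, since $(X,D)$ is log canonical and $K_X+D$ is semiample. Let $L$ be ample on $X$. Generic semipositivity, applied to the quotient of $\Omega^1_W(\log B)$ determined by $\cE^\vee$ and to the class $(\mu^*L)^{n-1}$, gives
\[
c_1(\cE)\cdot L^{n-1}\le0 .
\]

Choose generically independent $\theta_1,\dots,\theta_r\in\mathfrak v(Y)$. Their wedge product is a section of $\rho^*\det\cE$. Its zero divisor has nonpositive degree with respect to the ample class $\rho^*L$, so it is empty. Thus the $\theta_i$ form a frame of $\rho^*\cE$ on $Y^\circ$. Any element of $\mathfrak v(Y)$ is a combination of them with coefficients in $\OO(Y^\circ)=\C$. Hence $\dim\mathfrak v(Y)=r\le n$, and evaluation
\[
\mathfrak v(Y)\longrightarrow\cE|_{\rho(y)}
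\]
is an isomorphism for every $y\in Y^\circ$.

An element of the Galois group that fixes $y$ acts trivially on the right side, and therefore on $\mathfrak v(Y)$. Let $I$ be the normal subgroup generated by the elements that fix some prime divisor pointwise. Then $I$ acts trivially on $\mathfrak v(Y)$, and we take $Y_1=Y/I$.
\end{proof}

We now define the objects in Theorem~\ref{thm:torus}. Choose a quasi-\'etale Galois cover
\[
\pi:\tX\to X
\]
for which $\dim\mathfrak v(\tX)$ is maximal. Let $G=\Aut^0(\tX,\tD)$, and let $T$ be its maximal connected affine subgroup. By Chevalley's theorem, $T$ is normal and $G/T$ is an abelian variety. The orbits of an additive subgroup of $T$ would give a dominant family of affine lines in $U$. So there is no such subgroup, and $T$ is a torus.

Let $\cG\subset T_{X^\circ}$ be the saturated subsheaf whose pullback to $\tX$ is generically spanned by $\mathfrak v(\tX)$.

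\begin{corollary}\label{cor:tangent}
For every cover $\rho:Y\to X$, each element of $\mathfrak v(Y)$ lies generically in $\rho^*\cG$.
\end{corollary}

\begin{proof}
Let $Y'\to X$ be a Galois cover that dominates $Y$ and $\tX$. By Lemma~\ref{lem:descent} and maximality, the inclusion $\mathfrak v(\tX)\subset\mathfrak v(Y')$ is an equality.
\end{proof}

\begin{lemma}\label{lem:orbit}
Let $\Omega\subset\tX$ be the open set of smooth points whose $G$-orbit has maximal dimension. Suppose that $\tilde f:\PP^1\to\tX$ meets $\Omega$ and is tangent there to the $G$-orbits. Then $\tilde f$ maps a dense open subset of $\PP^1$ into one $T$-orbit.
\end{lemma}

\begin{proof}
The orbits in $\Omega$ are the leaves of a regular foliation, and $\tilde f^{-1}(\Omega)$ is connected. So it maps into one orbit $G/G_x$. The quotient $G/TG_x$ is an abelian variety, and the rational curve maps to a point of it. The fibers of $G/G_x\to G/TG_x$ are $T$-orbits.
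\end{proof}

\section{Rational curves with fixed punctures}\label{sec:family}

Fix a component $P$ of $D$ that dominates $Z$, and a closed subset $N\subset X$ of codimension at least two.

\subsection{A Mori fiber space}

The divisor $K_X+D-P$ is $\Q$-linearly equivalent over $Z$ to $-P$, so it is not pseudoeffective over $Z$. This remains true after adding a small ample $\Q$-divisor $L$, and $D-P+L$ is $\Q$-linearly equivalent to a big klt boundary. By \cite[Corollaries~1.3.3 and~1.4.2]{BCHM}, the corresponding MMP over $Z$ with scaling of $L$ ends with a Mori fiber space
\[
X\dashrightarrow X'\xrightarrow{\ \psi\ }Y .
\]
On every extremal ray that occurs, including that of $\psi$, the transform of $K_X+D$ has degree zero and the transform of $L$ has positive degree. Hence the transform of $P$ has positive degree.

Write $D'$ and $P'$ for the transforms on $X'$. By Proposition~\ref{prop:mmp} with $A=P$, the variety $U'=X'\setminus D'$ is an open subset of $U$ that meets every prime divisor of $U$.

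The relative Picard number of $\psi$ is one, so $P'$ and $D'$ are $\psi$-ample. Consequently
\begin{equation}\label{eq:affine}
\psi:U'\to Y\quad\text{is an affine morphism.}
\end{equation}
Moreover $X'$ is klt, and $-K_{X'}$ is numerically equivalent to $D'$ over $Y$. So a general fiber of $\psi$ is a klt Fano variety.

Let $X^\flat\subset X^\circ\setminus N$ be the locus where $X\dashrightarrow X'$ is an open immersion. We also view it as an open subset of $X'$, where its complement has codimension at least two.

\subsection{The family}

We use the logarithmic deformation count of \cite{KMc}, in its simplest case of transverse contacts.

\begin{proposition}\label{prop:family}
There are a finite set $\Sigma\subset\PP^1$ containing $\infty$, a smooth variety $H$ of dimension $n$, and a morphism
\[
F:\PP^1\times H\to X^\flat
\]
with the following properties.
\begin{enumerate}
\item $F^{-1}(D)=\Sigma\times H$.
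\item Each curve $f_h=F(\cdot,h)$ meets $P$ and is contracted by $\psi$.
\item The map $e_z=F(z,\cdot):H\to X$ is dominant for all but finitely many $z$ in $\Gamma=\PP^1\setminus\Sigma$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \cite{Xu,CT2}, the smooth locus of a general fiber of $\psi$ contains a free rational curve. The morphism $\psi$ is smooth along this curve, so the curve is also free in the smooth locus of $X'$. Its deformations are contracted by $\psi$. Evaluation is smooth on the space of free curves. Hence a very general deformation $f$ lies in $X^\flat$, is transverse to $D$, and passes through a point $x\in U'$ that lies on no affine line of $U$; see \cite[II.3.5 and II.3.7]{Kol96} and Lemma~\ref{lem:few}.

Put $\Sigma=f^{-1}(D)$. This set is nonempty, since $P'$ is $\psi$-ample. Choose the coordinate so that $\infty\in\Sigma$ and $f(0)=x$. The degree of $K_{X'}+D'$ on $f$ is zero, so $\Hom(\PP^1,X^\flat)$ has dimension
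\[
n-\deg f^*K_{X'}=n+\#\Sigma
\]
at $f$. For each $p\in\Sigma$, the requirement that $p$ map into $D$ is locally one equation. The locus defined by these requirements therefore has an irreducible component $H$ through $f$ with $\dim H\ge n$. Give $H$ its reduced structure, and remove the maps with image in $D$. For $h\in H$, the divisor $f_h^*D$ contains $\Sigma$ and has degree $\#\Sigma$. This proves (1). Property (2) holds because the numerical class is constant on $H$.

The maps in the fiber $e_0^{-1}(x)$ send $\Gamma$ into $U'\cap\psi^{-1}(\psi(x))$. By \eqref{eq:affine}, this set is contained in an affine open subset of $U'$. By Corollary~\ref{cor:rigid} and the choice of $x$, the fiber contains no curve. Hence $\dim H=n$ and $e_0$ is dominant. Replace $H$ by its smooth locus. Then $e_0$ is \'etale at some $h$, and so $e_z$ is \'etale at $h$ for all but finitely many $z$.
\end{proof}

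\subsection{Pluricanonical forms}

Choose $m>0$ and a section $s$ of the line bundle $\OO_X(m(K_X+D))$ that vanishes along no component of $D$. We regard $s$ as a rational $m$-canonical form. Since $(X,D)$ is log canonical, $\ord_vs\ge-m$ for every divisorial valuation $v$ of $\C(X)$. Equality holds for the components of $D$.

\begin{lemma}\label{lem:forms}
There is a countable set $\mathcal W$ of divisorial valuations of $\C(H)$ with the following property. If $z\in\Gamma$, the map $e_z$ is dominant, and a divisorial valuation $w$ restricts through $e_z$ to a positive multiple of $\ord_Q$ for a component $Q$ of $D$, then $w\in\mathcal W$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:family}(1), logarithmic one-forms on $(X^\flat,D)$ pull back to sections of
\[
\Omega^1_{\PP^1\times H}(\log(\Sigma\times H))=\mathrm{pr}_1^*\Omega^1_{\PP^1}(\log\Sigma)\oplus\mathrm{pr}_2^*\Omega^1_H .
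\]
Projecting to the second summand, we obtain from $s$ a regular section of $\mathrm{pr}_2^*\omega_H^{\otimes m}$ on all of $\PP^1\times H$. Such a section is pulled back from $H$. Therefore
\[
\sigma=e_z^*s
\]
does not depend on $z\in\Gamma$.

Suppose that $e_z$ is dominant. A divisorial valuation $w$ of $\C(H)$ restricts to $rv$, where $v$ is a divisorial valuation of $\C(X)$ and $r$ is the ramification index. The ramification formula reads
\[
\ord_w\sigma+m=r\,(\ord_vs+m).
\]
So $\ord_w\sigma\ge-m$ for every $w$, with equality for the valuations in the statement. Let $\mathcal W$ be the set of all $w$ for which equality holds. Take a smooth projective model of $H$ on which $\operatorname{div}\sigma$ has SNC support. The elements of $\mathcal W$ are the log canonical places of the divisor $-\frac1m\operatorname{div}\sigma$, whose coefficients are at most $1$. They are monomial valuations with integer weights along its strata, and so they form a countable set.
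\end{proof}

\subsection{Regularity of the derivative}

Suppose that $z\in\Gamma$ and that $e_z$ is dominant. Let $Y_z\to X$ be the normalization of $X$ in the finite extension $e_z^*:\C(X)\to\C(H)$. The derivation
\[
\theta_z:\C(X)\to\C(H),\qquad
\theta_z(\varphi)=\bigl(\partial F^*\varphi\bigr)\big|_{\{z\}\times H},
\]
where $\partial$ is differentiation in the coordinate of $\Gamma$, is a rational section of the pullback of $T_X$ to $Y_z$.

\begin{proposition}\label{prop:regular}
For all $z\in\Gamma$ outside a countable set, $\theta_z\in\mathfrak v(Y_z)$.
\end{proposition}

\begin{proof}
For each $w\in\mathcal W$, choose a smooth variety $H_w$ with a prime divisor $E_w$ such that $w=\ord_{E_w}$ and $H_w\setminus E_w$ is an open subset of $H$. Let $\eta_w$ be the generic point of $E_w$. The rational map $F:\Gamma\times H_w\dashrightarrow X$ is defined in codimension one. It is therefore defined at $(z,\eta_w)$ for all but finitely many $z$. We exclude these finitely many values for every $w\in\mathcal W$, together with the values for which $e_z$ is not dominant.

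Fix one of the remaining $z$. Let $w$ be the valuation of a prime divisor of $Y_z$, and let $Q\subset X$ be the image of that divisor. We show that $\theta_z$ is regular at $w$.

\smallskip\noindent\emph{The case $Q\subset D$.}
By Lemma~\ref{lem:forms}, $w\in\mathcal W$. So $F$ induces a local homomorphism from $\OO_{X,Q}$ to the regular local ring $R$ of $\Gamma\times H_w$ at $(z,\eta_w)$. Let $x$ and $y$ be local equations of $Q$ and $E_w$. Away from $\Gamma\times E_w$, the map $F$ takes values in $U$. Hence $F^*x=uy^r$ with $u$ a unit of $R$. The derivation $\partial$ preserves $R$ and annihilates $y$. It follows that
\[
\frac{\partial F^*x}{F^*x}=\frac{\partial u}{u}\in R,\qquad
\partial F^*\varphi\in R\quad\text{for }\varphi\in\OO_{X,Q}.
\]
The forms $dx/x$ and $d\varphi$ generate $\Omega^1_X(\log D)$ at the generic point of $Q$. Restricting to $\{z\}\times H_w$, we see that $\theta_z$ is regular at $w$ as a section of the pullback of $T_X(-\log D)$.

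\smallskip\noindent\emph{The case $Q\not\subset D$.}
The generic point of $Q$ lies in $U'$. Let $Y_0\subset Y$ be an affine open neighborhood of its image. Then $V=U'\cap\psi^{-1}(Y_0)$ is affine by \eqref{eq:affine}. The curves $f_h$ are contracted by $\psi$, so $F$ maps $\Gamma\times H_0$ into $V$ for some dense open $H_0\subset H$.

Embed $V$ in an affine space, and expand $F$ at $z$ as in Lemma~\ref{lem:rescale}. The center of $w$ lies in $V$, so $w(c_{j,0})\ge0$ for all $j$. Suppose that $w(c_{j,1})<0$ for some $j$. The lemma gives an affine line in $V$ over the residue field of $w$, whose origin maps to the generic point of $Q$. Spreading it out, we obtain a family of affine lines in $U$ whose image contains a dense subset of $Q$. This contradicts \eqref{eq:few}. Hence $w(c_{j,1})\ge0$ for all $j$. The $c_{j,1}$ are the values of $\theta_z$ on the coordinates of $V$, so $\theta_z$ is regular at $w$.
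\end{proof}

\begin{corollary}\label{cor:curves}
For general $h\in H$, every lift of $f_h$ to $\tX$ maps a dense open subset of $\PP^1$ into one $T$-orbit.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:regular} and Corollary~\ref{cor:tangent}, the rational section $dF(\partial)$ of $F^*(T_X/\cG)$ vanishes along $\{z\}\times H$ for infinitely many $z$. It is therefore zero, and a general $f_h$ is tangent to $\cG$. Since $F$ is dominant, the lifts of a general $f_h$ meet $\Omega$. Now apply Lemma~\ref{lem:orbit}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:torus}}

\noindent\emph{Assertion (1).}
The pair $(\tX,\tD)$ is log canonical, and $\C(Z)$ is generated by ratios of sections of $m(K_{\tX}+\tD)$ for sufficiently divisible $m$. It suffices to show that $T$ acts trivially on these sections. Otherwise some nonzero section has weight $k\neq0$ under a subgroup $\Gm\subset T$. The variety $\tX$ is equivariantly birational to a product $\Gm\times B$. There the section has the form
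\[
t^k\,b\,\Bigl(\frac{dt}{t}\wedge\eta\Bigr)^{\otimes m},
\]
with $b$ a rational function and $\eta$ a rational top form on $B$. Its orders along $t=0$ and $t=\infty$ are $k-m$ and $-k-m$. One of them is less than $-m$, which contradicts log canonicity.

\smallskip\noindent\emph{Assertion (2).}
Suppose that $\ord_{\tP}g\ne0$ for some nonzero $g\in\C(\tX)^T$. We may assume that $\ord_{\tP}g>0$. Apply the constructions of this section to $P=\pi(\tP)$, taking for $N$ the image of the indeterminacy locus of $g:\tX\dashrightarrow\PP^1$.

Let $h\in H$ be general, and choose $p$ with $f_h(p)\in P$. By purity, $\pi$ is \'etale over $X^\flat$. So $f_h$ has a lift $\tilde f$ with $\tilde f(p)\in\tP$. The map $g$ is defined along the whole of $\tilde f$. The morphism $g\circ\tilde f$ vanishes at $p$, and it is constant by Corollary~\ref{cor:curves}. Thus $f_h$ lies in the image of the zero divisor of $g$. This contradicts the dominance of $F$.

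It follows that restriction embeds $\C(\tX)^T$ in $\C(\tP)^T$. For a torus acting on a variety, the general stabilizer is the kernel of the action. So $\C(\tX)^T$ has transcendence degree $n-\dim T$, and the general $T$-orbit in $\tP$ has dimension at most $\dim T-1$. The kernel of the action on $\tP$ therefore has positive dimension.\qed

\part{Calabi--Yau pairs and affine manifolds}\label{part:appl}

We apply Theorem~\ref{thm:torus} first to a Calabi--Yau pair, where $Z$ is a point, and then to a minimal model of an affine manifold.

\section{Calabi--Yau pairs}\label{sec:CY}

Let $(X,D)$ be a log smooth Calabi--Yau pair of dimension $n\geq2$ such that $U$ contains no $\A^1$-uniruled divisor. The cover in Theorem~\ref{thm:torus} is \'etale, and we replace $(X,D)$ by it. Then a torus $T$ acts faithfully on $(X,D)$, and each component $D_i$ of $D$ is fixed pointwise by an injective one-parameter subgroup $\lambda_i$.

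A torus that acts faithfully on a connected manifold acts faithfully on the tangent space at each fixed point. So, after changing its sign if necessary, $\lambda_i$ has weight $1$ on the normal bundle of $D_i$.

\subsection{Neighborhoods of strata}

A \emph{stratum} is a connected component $S$ of an intersection of $k\ge0$ components of $D$, which we number $D_1,\dots,D_k$. Let $S^\circ\subset S$ be the complement of the other components.

\begin{lemma}\label{lem:strata}
We have $k\le\dim T$. The stratum $S$ has a $T$-invariant open neighborhood $X_S$ that is equivariantly isomorphic to the total space of
\[
N_{S/X}=\bigoplus_{i=1}^k\OO_X(D_i)|_S .
\]
The open set $U\cap X_S$ consists of the vectors over $S^\circ$ with all $k$ coordinates nonzero. In particular, it is a principal $\Gm^k$-bundle over $S^\circ$.
\end{lemma}

\begin{proof}
For $i,j\le k$, the weight of $\lambda_i$ on $\OO_X(D_j)|_S$ is $\delta_{ij}$. So $\lambda_1,\dots,\lambda_k$ are independent, and $k\le\dim T$.

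The product $\lambda=\lambda_1\cdots\lambda_k$ fixes $S$ pointwise and acts on $N_{S/X}$ by scalar multiplication. Let $X_S$ be the set of points $x$ for which $q(x)=\lim_{t\to0}\lambda(t)x$ lies in $S$. By Bia\l ynicki-Birula's theorem \cite{BB}, $X_S$ is open and $q:X_S\to S$ is locally a product with $\A^k$, on which $\lambda$ acts by scalars. Maps that commute with scalars are linear. Hence $X_S$ is the vector bundle $N_{S/X}$, and $T$ acts on it linearly.

For $i\le k$, the divisor $D_i\cap X_S$ is fixed by $\lambda_i$, so it is the $i$-th coordinate hyperplane. Any other component $D_j$ is closed and invariant, which gives
\[
D_j\cap S\subset D_j\cap X_S\subset q^{-1}(D_j\cap S).
\]
The right side is a smooth divisor, each of whose components meets $D_j\cap S$. The middle term is a union of some of these components, and so it is the union of all of them.
\end{proof}

If $S^\circ=S$, adjunction gives $K_S\sim_\Q0$.

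\subsection{Proof of Theorem~\ref{thm:CY}}

\noindent\emph{The rationally connected case.}
Suppose that $X$ is rationally connected and that $U$ contains no $\A^1$-uniruled divisor. Then $X$ is simply connected, so no cover was needed above. Take a stratum $S$ of minimal dimension. It satisfies $S^\circ=S$, and so $K_S\sim_\Q0$. It is also rationally connected, because $X_S$ dominates it. Hence $S$ is a point, and $\dim T=n$ by Lemma~\ref{lem:strata}.

Thus $X$ is a toric variety, and the invariant divisor $D$ is contained in its toric boundary $B$. The effective divisor $B-D$ is numerically trivial, so $D=B$. This proves (1).

\smallskip\noindent\emph{The general case.}
Suppose that a finite \'etale cover of $U$ is a torus bundle as in (2). An affine line in $U$ would lift to the cover and project to a point of $S$. It would then lie in a torus, which is impossible.

Conversely, suppose that $U$ contains no affine line, and pass to the cover considered above. Let $y\in X$ be a fixed point of $T$, and let $S$ be the stratum with $y\in S^\circ$. Principal $\Gm^k$-bundles on $\A^1$ are trivial. So, by Lemma~\ref{lem:strata}, $S^\circ$ contains no affine line.

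We claim that $T$ acts trivially on $S$. Otherwise some one-parameter subgroup $\mu$ has a positive weight on the tangent space of $S$ at $y$. By \cite{BB}, there is a point $x\ne y$ of $S$ with $\lim_{t\to0}\mu(t)x=y$. Since $S\setminus S^\circ$ is closed and invariant, $t\mapsto\mu(t)x$ is an affine line in $S^\circ$. This proves the claim.

Consequently $T$ acts faithfully and diagonally on the fibers of $N_{S/X}$, and $\dim T=k$. By Lemma~\ref{lem:strata}, no point lies on $k+1$ components of $D$, so $S^\circ=S$. Therefore $K_S\sim_\Q0$, the manifold $S$ contains no rational curve, and $U\cap X_S$ is a principal $\Gm^k$-bundle over $S$.

It remains to find one such $S$ with $U\subset X_S$. Choose a one-parameter subgroup $\mu$ with the same fixed points as $T$. For $x\in U$, let $S(x)$ be the stratum attached as above to the fixed point $\lim_{t\to0}\mu(t)x$. Then $x\in X_{S(x)}$, because this set is open and invariant. All fiber coordinates of $x$ are nonzero, and its limit lies on the zero section. So all weights of $\mu$ on the fibers are positive, and every point of the dense open set $X_{S(x)}$ has its limit in $S(x)$. Hence any two strata $S(x)$ and $S(x')$ meet. Both are minimal strata, so they are equal. This proves (2).\qed

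\section{Affine manifolds}\label{sec:affine}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
Resolve a projective closure of $U$ along its boundary. This gives a smooth compactification $X$ with SNC boundary $D$, and an effective ample divisor $A$ with $\Supp A=D$. If $K_X+D$ were not pseudoeffective, it would be negative on a covering family of curves \cite{BDPP}. By Lemma~\ref{lem:negative}, this contradicts \eqref{eq:few}. So $K_X+D$ is pseudoeffective.

\smallskip\noindent\emph{A minimal model.}
For small rational $\varepsilon>0$ and a general effective $A_1\sim_\Q A$, the divisor $D-\varepsilon A+\varepsilon A_1$ is a big klt boundary that is $\Q$-linearly equivalent to $D$. By \cite[Corollaries~1.4.2 and~3.9.2]{BCHM}, the $(K_X+D)$-MMP with scaling of $A$ ends with a $\Q$-factorial dlt pair $(X',D')$ on which $K_{X'}+D'$ is semiample. The base $Z$ of its fibration has dimension $\kbar(U)$; in particular, $\kbar(U)\geq0$.

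The scaling divisor is positive on every contracted ray. By Proposition~\ref{prop:mmp}, $U'=X'\setminus D'$ is open in $U$, with complement of codimension at least two.

\smallskip\noindent\emph{The action.}
Apply Theorem~\ref{thm:torus} to $(X',D')$, and let $\tX$, $\tD$, $T$ be the result. By purity, $\tU'=\tX\setminus\tD$ is \'etale over $U'$, and it extends to a finite \'etale Galois cover $\tU\to U$. The variety $\tU$ is affine, and $\OO(\tU)=\OO(\tU')$. So the action of $T$ extends to $\tU$.

If the orbit of $x\in\tU$ is not closed, the Hilbert--Mumford criterion gives a one-parameter subgroup $\mu$ for which $\mu(t)x$ has a limit outside the orbit as $t\to0$. Then $x$ lies on an affine line. By Lemma~\ref{lem:few}, a very general orbit is therefore closed. The points with closed orbit and finite stabilizer form an open set, and their orbits are fibers of
\[
\tU\longrightarrow\tU/\!\!/T=\Spec\OO(\tU)^T .
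\]
Thus general orbits are closed, and $\dim\tU/\!\!/T=n-\dim T$.

\smallskip\noindent\emph{The dimension of the torus.}
Theorem~\ref{thm:torus}(1) gives $\dim Z\le n-\dim T$. For the other inequality, let $g\in\OO(\tU)^T$. The poles of $g$ on $\tX$ are components of $\tD$. By Theorem~\ref{thm:torus}(2), none of them dominates $Z$. So $g$ is regular, hence locally constant, on a general fiber of $\tX\to Z$. It is therefore algebraic over $\C(Z)$. This gives $n-\dim T\le\dim Z$, and so $\dim T=n-\kbar(U)$.

If $\kbar(U)=0$, then $\tU/\!\!/T$ is a point. Hence $\tU$ is a single orbit, and $\tU\simeq T$.

Finally, suppose that a nontrivial one-parameter subgroup fixes a point $y\in\tU$. It has a nonzero weight on the tangent space at $y$. By \cite{BB}, $y$ is the limit of one of its nontrivial orbits, and this gives an affine line. So if $U$ contains no affine line, all stabilizers are finite.
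\end{proof}

\subsection{Examples}

We close with three examples that show the limits of the statements.

\subsubsection{Affine lines need not be dense}
Let $V=\A^2\setminus\{xy=1\}$, the complement of a conic and a transverse line in $\PP^2$. The unit $xy-1$ is constant on any affine line, and the curve $xy=c$ is a torus for $c\ne0$. So every affine line in $V$ lies in one of the two axes. The product $V\times\Gm^{n-2}$ is the complement of the boundary in a rational log smooth Calabi--Yau pair, and its affine lines fill exactly two divisors. Thus the divisor in Theorem~\ref{thm:CY}(1) cannot be replaced by a dense set.

\subsubsection{The cover is necessary}
The involution $(x,y)\mapsto(-x,y^{-1})$ acts freely on $\Gm^2$. The quotient is a smooth affine surface with $\kbar=0$ and no affine line. It is not a torus, since its fundamental group is that of the Klein bottle.

\subsubsection{The condition $\kbar=0$ alone is not enough}
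Remove the origin from the surface $V$ above. The result has $\kbar=0$ and contains no affine line. It is not an \'etale quotient of a torus, since it is not affine. So the affineness hypothesis in Theorem~\ref{thm:affine} cannot be dropped.

\end{document}
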